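\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\calG}{\mathcal G}
\newcommand{\calO}{\mathcal O}

\title{Gravitational Instantons without Continuous Symmetries}
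\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C25; Secondary 53C21, 53C29}
\keywords{Ricci-flat four-manifolds, gravitational instantons, self-dual Weyl curvature, Killing fields, Eguchi--Hanson metric, Kasner metrics}

\begin{document}

\begin{abstract}
We construct complete, simply connected Ricci-flat four-manifolds with quadratic curvature decay which have holonomy $\mathrm{SO}(4)$ and no nonzero Killing field, not even a local one. These gravitational instantons are of Type III for both orientations. They are obtained by resolving the flat orbifold $(T^2\times\R^2)/\{\pm1\}$ with two Eguchi--Hanson spaces of each orientation, which answers a noncompact version of a question of Page. The obstruction to the gluing is a lattice sum, and we choose a configuration for which it changes sign with the shape of the torus. The remaining obstructions lie at infinity and are removed by a family of steady Ricci solitons containing the Kasner metrics.
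\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be an oriented \emph{gravitational instanton} in the sense of Li and Sun \cite{LiSunSurvey}, i.e. a complete, noncompact Ricci-flat four-manifold whose curvature decays at least quadratically. Its curvature consists of the two Weyl operators $W^\pm:\Lambda^\pm\to\Lambda^\pm$, whose eigenvalues we write as
\[
\alpha_\pm\geq\beta_\pm\geq\gamma_\pm .
\]
One says that $g$ is of \emph{Type I} if $W^+\equiv0$, of \emph{Type II} if $W^+$ has exactly two distinct eigenvalues everywhere, and of \emph{Type III} if it has three distinct eigenvalues generically.

The first two types are governed by complex geometry and are largely understood. Type I metrics are locally hyperk\"ahler (see \cite{SunZhang,LiSunSurvey}). Type II metrics are locally conformally K\"ahler and carry a Killing field, by the work of Derdzi\'nski \cite{Derdzinski}; their classification is the subject of \cite{BiquardGauduchon,Li}. Recently, Catino and Dameno \cite{CatinoDameno} proved that, under mild growth assumptions, a uniform bound $\beta_+\leq c\,\alpha_+$ with $c<1$ already forces one of these two types. What remains is the generic case, Type III.

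Here all the progress so far has relied on symmetry. The Type III examples given by the Chen--Teo metrics \cite{ChenTeo}, with the appropriate orientation, and by the harmonic map construction of Li and Sun \cite{LiSunHarmonic} are toric. Likewise, the recent existence, uniqueness and instability theorems of \cite{AADNS,ADN1,ADN2,KunduriLucietti,OzuchStability} assume one or two Killing fields. To our knowledge, every previously known gravitational instanton which is not locally hyperk\"ahler admits, at least locally, two commuting Killing fields. It is therefore natural to ask whether symmetry is \emph{forced} by the equations, in analogy with Hawking's rigidity theorem for black holes.

The main aim of this paper is to show that it is not. Recall that a \emph{Kasner metric} is a Ricci-flat metric of the form
\begin{equation}\label{eq:kasner}
g_K=dt^2+\sum_{j=1}^3t^{2p_j}d\xi_j^2,\qquad \sum_j p_j=\sum_j p_j^2=1.
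\end{equation}

\begin{theorem}\label{thm:main}
There is a simply connected four-manifold $X$, with $\chi(X)=6$, which carries, for every sufficiently small $\eps>0$, a complete Ricci-flat metric $g_\eps$ with the following properties.
\begin{enumerate}
\item Outside a compact set, $X$ is the product of a half-line with a flat manifold $T^3/\Z_2$, and
\[
|\nabla^k(g_\eps-g_K)|_{g_K}=O(t^{-\frac12-k}),\qquad k=0,1,2,
\]
for a Kasner metric $g_K$ depending on $\eps$. In particular, $(X,g_\eps)$ is a gravitational instanton with quadratic volume growth.
\item No open subset of $(X,g_\eps)$ admits a nonzero Killing field, and the isometry group of $g_\eps$ is finite.
\item The holonomy group of $g_\eps$ is $\mathrm{SO}(4)$.
\end{enumerate}
The metrics $g_\eps$ represent infinitely many homothety classes.
\end{theorem}

Thus hyperk\"ahler geometry, Hermitian geometry and the toric reduction do not exhaust the gravitational instantons. In terms of the Weyl curvature, we obtain the following consequence.

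\begin{corollary}\label{cor:typeIII}
The metrics $g_\eps$ are of Type III with respect to both orientations, and
\[
\sup_{\{W^+\neq0\}}\frac{\beta_+}{\alpha_+}=\sup_{\{W^-\neq0\}}\frac{\beta_-}{\alpha_-}=1.
\]
\end{corollary}

The construction goes back to the description of the K3 metrics, due to Gibbons--Pope \cite{GibbonsPope} and Page \cite{Page78}, as resolutions of $T^4/\{\pm1\}$ by sixteen Eguchi--Hanson spaces. Page \cite{Page81} asked whether some of these spaces could be inserted with the opposite orientation, which would give Ricci-flat metrics of generic holonomy. Brendle and Kapouleas \cite{BrendleKapouleas} computed the interaction between Eguchi--Hanson spaces of opposite orientations and showed that it obstructs the gluing in the chessboard configuration. Their obstruction is closely related to the one found by Biquard \cite{Biquard}, and Ozuch \cite{OzuchHigher} later found further ones. On noncompact flat orbifolds, the gluing with a single orientation was carried out by Biquard and Minerbe \cite{BiquardMinerbe} and gives hyperk\"ahler metrics.

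We show that Page's proposal succeeds on $(T^2\times\R^2)/\{\pm1\}$. We use the ansatz and the interaction term of \cite{BrendleKapouleas}, together with two new ingredients. The first is a configuration of the four Eguchi--Hanson spaces for which the interaction reduces to a single lattice sum $Q(s)$ that \emph{changes sign} as the shape $s$ of the torus varies (Lemma \ref{lem:sign}). On a compact orbifold the shape is not a free parameter, since the constant tensors give obstructions of their own. On $T^2\times\R^2$ these can be absorbed by logarithmic terms, at the price of changing the geometry of the end.

The second ingredient deals with these logarithms. There are three of them, while the relevant Ricci-flat ends depend on only two parameters. We therefore enlarge the Kasner family to a family of steady Ricci solitons (Lemma \ref{lem:soliton}) and solve the soliton equation on $X$. A maximum principle then shows that the solution is Ricci-flat.

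The paper is organized as follows. Section \ref{sec:blocks} describes the building blocks and computes their interaction. In Section \ref{sec:approx} we construct an approximate solution, and in Section \ref{sec:linear} we invert the linearized equation modulo four obstructions. In Section \ref{sec:existence} we make these obstructions vanish. Section \ref{sec:proof} contains the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:typeIII}.

\begin{remark}
Ends of Kasner type already occur for the Riemannian form of the periodic Schwarzschild solution \cite{Myers,KorotkinNicolai}, which is toric. Our exponents tend to $(0,0,1)$ as $\eps\to0$, and we do not determine whether $g_K$ is flat. Theorem \ref{thm:main} leaves open whether symmetry is forced for ALE, ALF or AF ends, and it does not answer Page's question in the compact case.
\end{remark}

\section{Eguchi--Hanson spaces and Kasner ends}\label{sec:blocks}

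We write $g_E$ for the Euclidean metric of $\R^4$, and we set $r=|x|$ and $(x_3,x_4)=(\rho\cos\theta,\rho\sin\theta)$. We fix a smooth function $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Let $L_g$ be the Lichnerowicz Laplacian, which equals $-\Delta$ on flat space, and let $B_gu=\dv u-\frac12d\tr u$. The linearization of the Ricci tensor is \cite{Besse}
\begin{equation}\label{eq:DRic}
D\Ric_g(u)=\tfrac12L_gu+\sym\nabla(B_gu).
\end{equation}

\subsection{The Eguchi--Hanson metric}
Define two orthogonal complex structures on $\R^4$ by
\[
Je_1=e_3,\quad Je_4=e_2,\qquad J'e_1=e_4,\quad J'e_3=e_2.
\]
They induce opposite orientations and are exchanged by the swap $x_3\leftrightarrow x_4$. Let $V$ be the group of diagonal matrices with entries $\pm1$ and determinant $1$. Its elements conjugate $J$ to $\pm J$ and $J'$ to $\pm J'$.

Put $\pi_J=dr^2+(dr\circ J)^2$. The Eguchi--Hanson metric \cite{EguchiHanson}
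\[
g^J_\eps=\Big(1+\frac{\eps^4}{r^4}\Big)^{-1/2}\pi_J+\Big(1+\frac{\eps^4}{r^4}\Big)^{1/2}(g_E-\pi_J)
\]
extends to a complete hyperk\"ahler metric on the resolution $T^*S^2$ of $\R^4/\{\pm1\}$, with $r=0$ on the exceptional sphere. It is $V$-invariant, nonflat, and anti-self-dual for the orientation of $J$. Its Killing fields are the linear fields $x\mapsto Sx$ with $S$ skew-symmetric and $SJ=JS$. For $r\geq\eps$,
\begin{equation}\label{eq:EHexp}
g^J_\eps=g_E+\tfrac12\eps^4T_J+O(\eps^8r^{-8}),
\end{equation}
where
\begin{equation}\label{eq:T}
T_J=r^{-4}(g_E-2\pi_J)=-\tfrac14\big(\nabla^2r^{-2}+\nabla^2r^{-2}(J\cdot,J\cdot)\big).
\end{equation}
By the second expression, $T_J$ is harmonic, trace-free and divergence-free. The same notation will be used for $J'$.

The tensor $o_\eps=2\,\partial g^J_\eps/\partial(\eps^4)$ is smooth on $T^*S^2$, $V$-invariant, trace-free and divergence-free, and
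\begin{equation}\label{eq:o}
Lo_\eps=0,\qquad |o_\eps|=\frac{2}{r^4+\eps^4},\qquad o_\eps=T_J+O(\eps^4r^{-8})\quad(r\geq\eps).
\end{equation}
We use the following known fact (see \cite{Biquard,BiquardMinerbe,BrendleKapouleas}). Every solution of $Lu=0$ on the Eguchi--Hanson space with $|u|=O(r^{-a})$ for some $a>0$ has the form $\omega\circ\eta$, where $\omega$ is a parallel self-dual form and $\eta$ generates the space of $L^2$ harmonic anti-self-dual forms. The tensor $o_\eps$ corresponds to a multiple of the K\"ahler form of $J$.

\begin{lemma}\label{lem:EH}
Let $\chi_0=1-\chi(r)$, and let $u$ be a $V$-invariant symmetric tensor on $(T^*S^2,g^J_1)$ with $|u|+r|\nabla u|=O(r^{-1/2})$. If
\[
\tfrac12Lu=\lambda\chi_0\,o_1,\qquad \int\chi_0\ip{u}{o_1}=0
\]
for some $\lambda\in\R$, then $\lambda=0$ and $u=0$.
\end{lemma}

\begin{proof}
Pair the equation with $o_1$ on $\{r\leq R\}$. The boundary term is $O(R^{-5/2})$, so $\lambda=0$ and $u=\omega\circ\eta$. The group $V$ acts through three distinct characters on the parallel forms asymptotic to $e^{13}+e^{42}$, $e^{12}+e^{34}$ and $e^{14}+e^{23}$. Since $o_1$ is invariant, $\eta$ transforms like the first of them. Hence $u$ is invariant only if it is a multiple of $o_1$, and the orthogonality condition gives $u=0$.
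\end{proof}

\subsection{The flat orbifold}
For $s>0$, let
\[
\Lambda_s=\{(m,ns,0,0):m,n\in\Z\},\qquad \Gamma=2\Lambda_s\rtimes\{\pm1\},\qquad \calO_s=\R^4/\Gamma.
\]
Thus $\calO_s=(T^2\times\R^2)/\{\pm1\}$ has four singular points, the images of $\Lambda_s$. To $y=(m,ns,0,0)$ we attach the complex structure $J_y=J$ if $m$ is even and $J_y=J'$ if $m$ is odd.

Let $\calG$ be the group generated by $V$ and by the two maps
\[
x\mapsto x+se_2,\qquad x\mapsto(x_1+1,x_2,x_4,x_3).
\]
It contains $\Gamma$ as a normal subgroup of finite index, acts transitively on $\Lambda_s$ with stabilizer $V$ at the origin, and preserves the assignment $y\mapsto\pm J_y$. From now on, \emph{invariant} means $\calG$-invariant. The invariant constant symmetric tensors are spanned by
\[
E_1=dx_1^2,\qquad E_2=dx_2^2,\qquad E_3=dx_3^2+dx_4^2.
\]

Since $\Lambda_s$ has rank two, the series
\[
H(x)=\frac12\sum_{y\in\Lambda_s}T_{J_y}(x-y)
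\]
converges, with all its derivatives, on $\R^4\setminus\Lambda_s$. Its sum is invariant, harmonic, trace-free and divergence-free, so $D\Ric_{g_E}(H)=0$. The average of $H$ over the torus is a constant multiple of $\int_{\R^2}(T_J+T_{J'})\,dx_1dx_2$, which is homogeneous of degree $-2$ in $(x_3,x_4)$. The remainder is harmonic and bounded for $\rho\geq1/2$ and has zero mean on every torus, so it decays exponentially in $\rho$ with all its derivatives.

Near the origin we write
\begin{equation}\label{eq:Hsplit}
H=\tfrac12T_J+C_s+h,
\end{equation}
with $C_s$ constant and $h(0)=0$. By $V$-invariance, $C_s$ is diagonal and $h$ is even, so $h=O(r^2)$. Moreover, $h$ is harmonic, trace-free and divergence-free. The next lemma is the interaction formula of \cite{BrendleKapouleas}, adapted to our configuration.

\begin{lemma}\label{lem:interaction}
On every small sphere about the origin of $\R^4$,
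\[
\int_{\{r=r_0\}}\big(\ip{\partial_rh}{T_J}-\ip{h}{\partial_rT_J}\big)=16\pi^2Q(s),
\]
where
\begin{equation}\label{eq:Q}
Q(s)=\sum_{m\ \mathrm{odd}}\ \sum_{n\in\Z}\frac{12m^2n^2s^2-(m^2+n^2s^2)^2}{(m^2+n^2s^2)^5}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\Delta r^{-2}=-4\pi^2\delta_0$, Green's formula and \eqref{eq:T} show that the integral equals
\[
-\pi^2\sum_{i,j}\big(\partial_i\partial_jh_{ij}+\partial_{Je_i}\partial_{Je_j}h_{ij}\big)(0).
\]
The first term vanishes because $\dv h=0$. In the second we insert \eqref{eq:T} for each summand of $H$ and use $\sum_i\partial_{Je_i}\partial_i=0$. The point $y\neq0$ then contributes
\[
\frac{\pi^2}{8}\,\big(q_y(\partial)^2r^{-2}\big)(y),\qquad q_y(\xi)=\ip{J\xi}{J_y\xi}.
\]
If $J_y=J$, then $q_y(\partial)=\Delta$ and the contribution is zero. If $J_y=J'$, then $q_y(\xi)=q(\xi):=-2\xi_1\xi_2+2\xi_3\xi_4$. The matrix of $q$ is trace-free and squares to the identity, so
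\[
q(\partial)r^{-2}=8q\,r^{-6},\qquad q(\partial)(q\,r^{-6})=(8-24)r^{-6}+48q^2r^{-10}.
\]
The contribution of $y$ is therefore $16\pi^2(3q(y)^2-|y|^4)|y|^{-10}$, and $q(y)=-2mns$.
\end{proof}

\begin{lemma}\label{lem:sign}
The function $Q$ is positive for small $s$ and negative for large $s$.
\end{lemma}

\begin{proof}
Each term of \eqref{eq:Q} is bounded in absolute value by $2(m^2+n^2s^2)^{-3}$, which justifies the following limits. As $s\to\infty$, only the terms with $n=0$ survive, and $Q(s)\to-\sum_{m\ \mathrm{odd}}m^{-6}<0$. As $s\to0$, the sums over $n$ become Riemann sums, and
\[
sQ(s)\longrightarrow\sum_{m\ \mathrm{odd}}|m|^{-5}\int_{\R}\Big(\frac{12t^2}{(1+t^2)^5}-\frac1{(1+t^2)^3}\Big)dt.
\]
The integral equals $\frac{15\pi}{32}-\frac{3\pi}{8}=\frac{3\pi}{32}>0$.
\end{proof}

We fix once and for all an interval $I=[s_0,s_1]$ with $Q(s_0)>0>Q(s_1)$.

\subsection{Steady solitons at infinity}
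For small $A=(A_1,A_2,A_3)\in\R^3$, set
\[
N=\sqrt{A_1^2+A_2^2+(1+A_3)^2},\qquad \kappa=A_1+A_2+1+A_3-N,
\]
and define, for $\rho>0$,
\[
g_A=\rho^{2A_1}dx_1^2+\rho^{2A_2}dx_2^2+\rho^{2N-2}d\rho^2+\rho^{2+2A_3}d\theta^2.
\]
Note that $g_A=g_E$ for $A=0$, and that
\begin{equation}\label{eq:Nkappa}
N\geq1+A_3,\qquad N=1+A_3+O(|A|^2),\qquad \kappa=A_1+A_2+O(|A|^2).
\end{equation}
These metrics are the Riemannian counterparts of the Kasner solutions with a dilaton \cite{Mueller}.

\begin{lemma}\label{lem:soliton}
We have $\Ric(g_A)+\nabla^2(\kappa\log\rho)=0$. If $\kappa=0$, then $g_A$ is a Kasner metric.
\end{lemma}

\begin{proof}
Let $t=\rho^N/N$. After a constant rescaling of $x_1,x_2,\theta$, the metric is $dt^2+\sum t^{2p_j}d\xi_j^2$ with $(p_1,p_2,p_3)=(A_1,A_2,1+A_3)/N$. Thus $\sum p_j^2=1$ and $\sum p_j-1=\kappa/N$. In the natural orthonormal frame,
\[
\Ric=\frac{\kappa}{Nt^2}\diag(1,-p_1,-p_2,-p_3),\qquad \nabla^2\log t=\frac1{t^2}\diag(-1,p_1,p_2,p_3).
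\]
Since $\kappa\log\rho=(\kappa/N)\log t$ up to a constant, the claims follow.
\end{proof}

We will return from solitons to Ricci-flat metrics by a maximum principle, in the same way as in \cite{FLW}.

\begin{lemma}\label{lem:max}
Let $(M,g)$ be a complete, connected, noncompact manifold with $\Ric+\frac12\mathcal L_Zg=0$. If $|Z|\to0$ at infinity, then $Z=0$.
\end{lemma}

\begin{proof}
Applying $B_g$ to the equation and using the contracted Bianchi identity, we get $\Delta Z+\Ric(Z)=0$. Hence
\[
\tfrac12\Delta|Z|^2=|\nabla Z|^2-\Ric(Z,Z)=|\nabla Z|^2+\tfrac12Z(|Z|^2),
\]
and the maximum principle applies to $|Z|^2$.
\end{proof}

\section{The approximate solution}\label{sec:approx}

From now on, $\eps$ is small and the parameters $(s,A)$ range over the box
\[
\mathcal B_\eps=I\times[-\eps^6,\eps^6]^3.
\]
All constants are independent of $\eps$, $s$ and $A$. We fix $r_0>0$ such that, for $s\in I$, the balls of radius $4r_0$ about the points of $\Lambda_s$ are disjoint and contained in $\{\rho<1\}$.

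The constant $C_s$ in \eqref{eq:Hsplit} is absorbed by the diagonal linear map $F_s=(1+\eps^4C_s)^{1/2}$. We resolve the singular point $0\in\calO_s$ by means of the Eguchi--Hanson metric $\hat g=F_s^*g^J_\eps$, and we put $\hat o=F_s^*o_\eps$. Since $F_s$ commutes with $V$, we can transport this resolution to the other singular points by $\calG$. The resulting manifold is $X$. Its diffeomorphism type does not depend on the parameters, and $\calG/\Gamma$ acts on it.

On $\{r\leq3r_0\}$ consider the metric
\[
\hat g+v,\qquad v=\eps^4\chi(r/\eps)\,h.
\]
By \eqref{eq:EHexp} and \eqref{eq:Hsplit}, it differs from $g_E+\eps^4H$ by $O(\eps^8)$ on $\{2r_0\leq r\leq3r_0\}$. We interpolate between the two metrics on this annulus with a fixed radial cutoff function, do the same at the other singular points by symmetry, and use $g_E+\eps^4H$ elsewhere. This gives an invariant metric $g'$ on $X$.

To modify the end, let $\phi=\chi(\rho)\log\rho$, and let $\Psi_A$ be the endomorphism of $TX$ which is the identity for $\rho\leq1$ and equals
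\[
\diag\big(e^{A_1\phi},e^{A_2\phi},e^{(N-1)\phi},e^{A_3\phi}\big)
\]
in the frame $\partial_1,\partial_2,\partial_\rho,\partial_\theta$ for $\rho\geq1$. We define
\[
\bar g=g'(\Psi_A\cdot,\Psi_A\cdot),\qquad f=\kappa\phi.
\]
For $\rho\geq2$ we then have $\bar g=g_A+\eps^4H(\Psi_A\cdot,\Psi_A\cdot)$.

The local length scale of $\bar g$ and the weight that we shall use are
\[
\ell=\begin{cases}\eps+\dist_{g_E}(\cdot,\Lambda_s)&\text{for }\rho\leq1,\\ \rho^N&\text{for }\rho>1,\end{cases}
\qquad w=\Big(\frac{\eps}{\ell}\Big)^{1/2}\leq1.
\]
The end is collapsed, so there we always work on the cover which unwinds $x_1$, $x_2$ and $\theta$. With this convention, there is $c>0$ such that the ball of radius $c\,\ell(x)$ about any point $x$ has coordinates in which $\ell(x)^{-2}\bar g$ is uniformly positive and bounded in $C^5$. On the end, one may take constant multiples of $x_1,x_2,\theta$ and $\rho^N$.

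For a symmetric tensor $u$, let $|u|_{k,x}$ be the sum of the suprema of $\ell^j|\nabla^ju|$, $j\leq k$, on this ball and of the corresponding scale-invariant $C^{1/2}$ seminorm of $\nabla^ku$. We set
\[
\|u\|_2=\sup_x\frac{|u|_{2,x}}{w(x)},\qquad \|F\|_0=\sup_x\frac{\ell(x)^2|F|_{0,x}}{w(x)}.
\]
Schauder estimates hold on these balls with uniform constants.

Finally, we introduce four compactly supported invariant tensors. The first one, $k_0$, equals $\eps^2(1-\chi(r/\eps))\,\hat o$ near the first exceptional sphere and is extended by symmetry. The others are
\[
k_j=-(\Delta_{g_E}\phi)\,E_j,\qquad j=1,2,3,
\]
and are supported in $\{1\leq\rho\leq2\}$. We have $\|k_0\|_0\leq C$ and $\|k_j\|_0\leq C\eps^{-1/2}$. Note also that $\int_{\R^2}\Delta\phi=2\pi$.

\begin{proposition}\label{prop:error}
We have
\[
\Ric(\bar g)+\nabla^2f=\sum_{j=1}^3A_jk_j+e,\qquad \|e\|_0\leq C\eps^6.
\]
\end{proposition}

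\begin{proof}
All the estimates below also hold for the first derivatives, with the natural powers of $\ell$, and hence for the H\"older seminorms.

On $\{r\leq2r_0\}$ we have $f=0$, $\Ric(\hat g)=0$ and $v=O(\eps^4\ell^2)$, so that
\begin{equation}\label{eq:inner}
\Ric(\bar g)=D\Ric_{\hat g}(v)+O(\eps^8\ell^2).
\end{equation}
For $r\leq2\eps$ this is $O(\eps^4)$. For $r\geq2\eps$ we have $D\Ric_{g_E}(v)=0$ and $\hat g-g_E=O(\eps^4r^{-4})$, which gives $O(\eps^8r^{-4})$. In both cases $\ell^2|e|\leq C\eps^6(\eps/\ell)^2\leq C\eps^6w$.

On the rest of $\{\rho\leq1\}$, away from the four balls, we have $\bar g=g_E+\eps^4H+O(\eps^8)$, and therefore $e=O(\eps^8)$.

On $\{1\leq\rho\leq2\}$, \eqref{eq:Nkappa} gives $\bar g=g_E+\eps^4H+a+O(\eps^{10})$, where $a=2\phi\sum A_jE_j$. Since $B_{g_E}a=-(A_1+A_2)d\phi$, we deduce from \eqref{eq:DRic} that
\[
D\Ric_{g_E}(a)+(A_1+A_2)\nabla^2\phi=-\tfrac12\Delta a=\sum_jA_jk_j.
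\]
Hence $e=O(\eps^8)$ here as well.

It remains to consider $\{\rho\geq2\}$. An orthonormal frame for $g_A$ is $\rho^{-N}D_i$, where
\begin{equation}\label{eq:frame}
D_1=\rho^{N-A_1}\partial_1,\quad D_2=\rho^{N-A_2}\partial_2,\quad D_3=\rho\partial_\rho,\quad D_4=\rho^{N-1-A_3}\partial_\theta.
\end{equation}
In this frame, the components of $\bar g-g_A$ are the Euclidean polar components of $\eps^4H$. The structure coefficients of the $D_i$ and the functions $D_if$ are constant. Consequently, $\rho^{2N}(\Ric(\bar g)+\nabla^2f)$ is a fixed smooth function of $A$, of these components, and of their first and second derivatives along the $D_i$. It vanishes when the components vanish, by Lemma \ref{lem:soliton}, and its linear part annihilates $H$ when $A=0$. Each $D_i$ differs from its value at $A=0$ by a factor $1+O(|A|\rho^{C|A|}\log\rho)$. Moreover, the components of $H$ are $\rho^{-2}$ times functions of $\theta$, up to exponentially small terms. We conclude that
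\[
\ell^2|e|\leq C(|A|\eps^4+\eps^8)\rho^{-1}\leq C\eps^6w.\qedhere
\]
\end{proof}

For a small invariant symmetric tensor $u$, we now define
\begin{equation}\label{eq:Phi}
\Phi(u)=\Ric(\bar g+u)+\tfrac12\mathcal L_{Z(u)}(\bar g+u),\qquad Z(u)=\big(df-B_{\bar g}u\big)^{\sharp_{\bar g}}.
\end{equation}
Then $\Phi(0)=\Ric(\bar g)+\nabla^2f$. By \eqref{eq:DRic}, $\Phi(u)=\Phi(0)+Pu+\mathcal N(u)$, where
\[
Pu=\tfrac12L_{\bar g}u+\tfrac12\mathcal L_{\nabla f}u
\]
and $\mathcal N(0)=0$. The uniform local geometry and the bound $w\leq1$ give, for $u,u'$ of small norm,
\begin{equation}\label{eq:quadratic}
\|\mathcal N(u)-\mathcal N(u')\|_0\leq C\big(\|u\|_2+\|u'\|_2\big)\|u-u'\|_2.
\end{equation}

\section{The linearized equation}\label{sec:linear}

\begin{proposition}\label{prop:linear}
For $\eps$ small, $(s,A)\in\mathcal B_\eps$ and every invariant $F$ with $\|F\|_0<\infty$, there is a unique triple $(u,\lambda,\mu)$, with $u$ invariant, $\|u\|_2<\infty$, $\lambda\in\R$ and $\mu\in\R^3$, such that
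\begin{equation}\label{eq:linear}
Pu=F+\lambda k_0+\sum_{j=1}^3\mu_jk_j,\qquad \int_X\ip{u}{k_0}_{\bar g}=0.
\end{equation}
It satisfies
\begin{equation}\label{eq:estimate}
\|u\|_2+|\lambda|+\eps^{-1/2}|\mu|\leq C\|F\|_0.
\end{equation}
\end{proposition}

\begin{proof}
For $\eps^{-1}\leq R\leq\infty$, we consider \eqref{eq:linear} on $X_R=\{\rho\leq R\}$. Let $u_{ij}$ denote the components of $u$ in the orthonormal frame $\rho^{-N}D_i$ of \eqref{eq:frame}. When $R$ is finite, we impose the additional conditions
\begin{equation}\label{eq:bc}
\begin{gathered}
u=0\quad\text{on }\{\rho=R\},\\
u_{11},\ u_{22}\ \text{and}\ u_{33}+u_{44}\ \text{have zero mean on }\{\rho=R/2\},
\end{gathered}
\end{equation}
the mean being taken with respect to $dx_1dx_2d\theta$. We claim that \eqref{eq:estimate} holds for all invariant solutions of finite norm, with $C$ independent of $R$.

Suppose not. Then there is a sequence of parameters and solutions, whose index we omit, with
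\[
\eps\to0,\qquad \|F\|_0\to0,\qquad \|u\|_2+|\lambda|+\eps^{-1/2}|\mu|=1.
\]
In particular $A\to0$ and $R\to\infty$. We pass to subsequences whenever necessary, and we assume that $s$, $\lambda$ and $\eps^{-1/2}\mu$ converge. All the limits below are taken in $C^2_{\mathrm{loc}}$. When the metric is rescaled, $u$ is rescaled by the same factor, so that its pointwise norm is unchanged.

\smallskip
\emph{Step 1: the Eguchi--Hanson regions.} Near the first exceptional sphere, $\eps^{-2}\bar g$ converges to $g^J_1$, and the limit of $(u,\lambda)$ satisfies the assumptions of Lemma \ref{lem:EH}. Hence $\lambda\to0$, and $u\to0$ uniformly on $\{\ell\leq K\eps\}$ for every fixed $K$.

\smallskip
\emph{Step 2: the orbifold.} The pair $\eps^{-1/2}(u,\mu)$ converges to an invariant solution $(u_\infty,\mu^\infty)$ of
\[
-\tfrac12\Delta u_\infty=\sum_j\mu_j^\infty k_j\qquad\text{on }\R^4\setminus\Lambda_s,
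\]
with $|u_\infty|\leq C\dist(\cdot,\Lambda_s)^{-1/2}$ and $|\nabla u_\infty|\leq C\dist(\cdot,\Lambda_s)^{-3/2}$. The singularities at $\Lambda_s$ are removable. Integrate the Cartesian components of the equation over $T^2\times\{\rho\leq K\}$. The boundary term is $O(K^{-1/2})$ and $\int\Delta\phi\neq0$, so $\mu^\infty=0$. Then $u_\infty$ is harmonic and decays, hence vanishes. Thus $\eps^{-1/2}\mu\to0$, and $|u|/w\to0$ uniformly on $\{K^{-1}\leq\ell\leq K\}$.

By the interior and boundary Schauder estimates, there must now be points $x$ at which $|u|/w$ is bounded below by a positive constant. By Steps 1 and 2, either $\ell(x)\to0$ and $\ell(x)/\eps\to\infty$, or $\ell(x)\to\infty$.

\smallskip
\emph{Step 3: the necks.} In the first case, rescale the metric by $\ell(x)^{-2}$. Then $u/w(x)$ converges to a nonzero harmonic tensor on $\R^4\setminus\{0\}$ bounded by $Cr^{-1/2}$. Its singularity is removable and it decays at infinity, a contradiction.

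\smallskip
\emph{Step 4: the end.} In the second case, let $\rho_*=\rho(x)$ and introduce
\[
t=(\rho/\rho_*)^N,\qquad \xi_j=N\rho_*^{A_j-N}x_j\quad(j=1,2),\qquad \vartheta=N\rho_*^{1+A_3-N}\theta.
\]
In these coordinates $N^2\rho_*^{-2N}\bar g$ converges to the flat metric
\[
d\xi_1^2+d\xi_2^2+dt^2+t^2d\vartheta^2.
\]
The periods of $\xi_1$ and $\xi_2$ tend to zero. By \eqref{eq:Nkappa}, we may assume that $N\rho_*^{1+A_3-N}\to b\in[0,1]$.

The tensors $u/w(x)$ converge to a nonzero harmonic tensor $U$, independent of $\xi_1$ and $\xi_2$, with $|U|\leq Ct^{-1/2}$. It is defined either for all $t>0$, or for $0<t\leq T$. In the latter case it satisfies the limit of \eqref{eq:bc} at $t=T$ and $t=T/2$.

Since $U$ is also the limit of the torus averages of $u/w(x)$, it inherits the symmetries given by the linear parts of $\calG$. The element $\diag(-1,-1,1,1)$ shows that $U_{ij}=0$ for $i\leq2<j$. The element $x\mapsto(-x_1,x_2,x_4,-x_3)$, which rotates $\theta$ by a quarter turn, shows that the functions
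\[
U_{11},\qquad U_{22},\qquad U_{33}+U_{44},\qquad z=U_{33}-U_{44}+2iU_{34}
\]
have period $\pi b/2$ in $\vartheta$, and that $U_{12}$ changes sign under this translation. If $b=0$, this means that the first four functions are independent of $\vartheta$ and that $U_{12}=0$. Therefore, the frequencies $\nu$ in $\vartheta$ satisfy $\nu=0$ or $|\nu|\geq4$ for the first four functions, and $|\nu|\geq2$ for $U_{12}$.

The functions $U_{11}$, $U_{22}$, $U_{12}$, $U_{33}+U_{44}$ and $e^{2i\vartheta}z$ are components of $U$ in a parallel frame, so they are harmonic for $dt^2+t^2d\vartheta^2$. It follows that the means of $U_{11}$, $U_{22}$ and $U_{33}+U_{44}$ are combinations of $1$ and $\log t$, and that every other Fourier coefficient is a combination of $t^m$ and $t^{-m}$ for some $m\geq2$. The bound $|U|\leq Ct^{-1/2}$ excludes $t^{-m}$. If $t$ ranges over $(0,\infty)$, it also excludes $t^m$, $1$ and $\log t$. Otherwise, these terms are excluded by the conditions at $t=T$ and $t=T/2$. Hence $U=0$, and this contradiction proves the claim.

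\smallskip
For finite $R$, the Dirichlet problem for $P$ on invariant tensors has index zero, since $P$ is a lower-order perturbation of $\frac12\nabla^*\nabla$. Problem \eqref{eq:linear}, \eqref{eq:bc} adds to it four scalar unknowns and four scalar conditions, so it also has index zero. By the claim it is injective, hence solvable. Letting $R\to\infty$, we obtain a solution on $X$ satisfying \eqref{eq:estimate}. Uniqueness is the claim for $R=\infty$.
\end{proof}

\section{Ricci-flat metrics}\label{sec:existence}

We first solve the nonlinear equation modulo the tensors $k_0,\dots,k_3$.

\begin{proposition}\label{prop:nonlinear}
For $\eps$ small and $(s,A)\in\mathcal B_\eps$, there are a smooth invariant tensor $u$ and $(\lambda,\mu)\in\R\times\R^3$ such that
\begin{equation}\label{eq:nonlinear}
\Phi(u)=\lambda k_0+\sum_{j=1}^3\mu_jk_j,\qquad \|u\|_2\leq C\eps^6,\qquad |\mu-A|\leq C\eps^{13/2}.
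\end{equation}
For fixed $\eps$, the pair $(\lambda,\mu)$ depends continuously on $(s,A)$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:error}, the equation reads
\[
Pu=-e-\mathcal N(u)+\lambda k_0+\sum_j(\mu_j-A_j)k_j.
\]
Proposition \ref{prop:linear} turns it into a fixed point problem on the set of invariant tensors with $\int\ip{u}{k_0}=0$ and $\|u\|_2\leq\eps^5$. By \eqref{eq:quadratic}, the corresponding map is a contraction of this set. Its unique fixed point satisfies the stated bounds by \eqref{eq:estimate}, and it is smooth by elliptic regularity.

To prove continuity, fix $\eps$ and take a convergent sequence of parameters. The corresponding manifolds can be identified equivariantly so that $\bar g$, $f$ and the $k_j$ converge smoothly on compact sets. Any subsequence of the solutions $(u,\lambda,\mu)$ has a further subsequence converging locally to a solution for the limiting parameters, with $\int\ip{u}{k_0}=0$ and $\|u\|_2\leq C\eps^6\leq\eps^5$. By uniqueness, this limit is the fixed point found above.
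\end{proof}

\begin{lemma}\label{lem:lambda}
There is a number $c=c(\eps,s)>0$ such that
\[
c\,\lambda=-4\pi^2\eps^4Q(s)+O(\eps^{13/2}).
\]
\end{lemma}

\begin{proof}
We pair \eqref{eq:nonlinear} with $\hat o$ on $\Omega=\{r\leq r_0\}$, using the metric $\hat g$. The tensors $k_1,k_2,k_3$ and the function $f$ vanish on $\Omega$, so
\[
c\,\lambda=\int_\Omega\ip{\Ric(\bar g)+\tfrac12L_{\bar g}u+\mathcal N(u)}{\hat o},\qquad c=\int_\Omega\ip{k_0}{\hat o}>0.
\]
Recall that $|\hat o|\leq C\ell^{-4}$. By \eqref{eq:quadratic}, the term $\mathcal N(u)$ contributes at most $C\eps^{12}\int_\Omega\ell^{-6}=O(\eps^{10})$.

Next, $|(L_{\bar g}-L_{\hat g})u|\leq C\eps^{10}w$ and $\int_\Omega w\,\ell^{-4}\leq C$. Since $L_{\hat g}\hat o=0$, the integral of $\ip{L_{\hat g}u}{\hat o}$ is a boundary term, of size $O(\eps^{13/2})$.

By \eqref{eq:inner}, we may replace $\Ric(\bar g)$ with $D\Ric_{\hat g}(v)$, up to an error $O(\eps^8)$. Using \eqref{eq:DRic}, $L_{\hat g}\hat o=0$ and $\dv\hat o=0$, we find
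\[
\int_\Omega\ip{D\Ric_{\hat g}(v)}{\hat o}
=\int_{\partial\Omega}\Big(\tfrac12\ip{v}{\nabla_n\hat o}-\tfrac12\ip{\nabla_nv}{\hat o}+\hat o\big((B_{\hat g}v)^\sharp,n\big)\Big),
\]
where $n$ is the outer unit normal. Near $\partial\Omega$ we have $\hat g=g_E+O(\eps^4)$, $\hat o=T_J+O(\eps^4)$, $v=\eps^4h$ and $B_{g_E}h=0$. As $\partial\Omega$ is the quotient of a sphere by $\pm1$, Lemma \ref{lem:interaction} shows that the last integral is $-4\pi^2\eps^4Q(s)+O(\eps^8)$.
\end{proof}

\begin{proposition}\label{prop:existence}
For every small $\eps$, there is $(s,A)\in\mathcal B_\eps$, with $\kappa=0$, for which $g_\eps=\bar g+u$ is a complete Ricci-flat metric on $X$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:lambda} and the choice of $I$, we have $\lambda<0$ on the face $s=s_0$ of $\mathcal B_\eps$ and $\lambda>0$ on the face $s=s_1$. By \eqref{eq:nonlinear}, $\pm\mu_j>0$ on the face $A_j=\pm\eps^6$. The Poincar\'e--Miranda theorem therefore gives a point of $\mathcal B_\eps$ at which $\lambda=0$ and $\mu=0$.

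For these parameters, the metric $g_\eps=\bar g+u$ is complete and satisfies
\[
\Ric(g_\eps)+\tfrac12\mathcal L_Zg_\eps=0,\qquad Z=Z(u).
\]
Since $|df|=O(\ell^{-1})$ and $|B_{\bar g}u|=O(\ell^{-3/2})$, the field $Z$ tends to zero at infinity. Lemma \ref{lem:max} gives $Z=0$, so $g_\eps$ is Ricci-flat. Finally, $\ell|Z|\to|\kappa|$ at infinity, whence $\kappa=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:typeIII}}\label{sec:proof}

The only continuous symmetry of $\calO_s$ is the rotation of $\R^2$, and it does not commute with $J$. The next proposition turns this observation into a statement about $g_\eps$.

\begin{proposition}\label{prop:killing}
For $\eps$ small, $(X,g_\eps)$ has no nonzero Killing field.
\end{proposition}

\begin{proof}
Otherwise, there are nonzero Killing fields $K$ along a sequence $\eps\to0$, for which we may assume that $s$ converges. A Killing field is determined by its $1$-jet at a point. We can thus normalize
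\[
\eps^{-1}|K(p)|+|\nabla K(p)|=1,
\]
where $p$ lies on the first exceptional sphere. By the construction and \eqref{eq:nonlinear}, on each region $\{\rho\leq\mathrm{const}\}$ we have
\begin{equation}\label{eq:curv}
|\Rm|\leq C(\eps^4\ell^{-6}+\eps^4).
\end{equation}

Consider a unit-speed curve $\sigma(\tau)$ of bounded length which starts at $p$ and satisfies $\ell(\sigma(\tau))\geq c(\eps+\tau)$. Let $m(\tau)$ be the maximum of $1$ and of $|\nabla K|$ on $\sigma([0,\tau])$. Then $|K|\leq(\eps+\tau)m$. The Killing identity $|\nabla^2K|\leq C|\Rm||K|$ gives
\[
m'\leq C|\Rm|(\eps+\tau)\,m,
\]
and $\int|\Rm|(\eps+\tau)\,d\tau\leq C$ by \eqref{eq:curv}. By Gronwall's lemma,
\begin{equation}\label{eq:Kbound}
|\nabla K|\leq C,\qquad |K|\leq C\ell
\end{equation}
on $\{r\leq r_0\}$ and on each compact subset of the regular part of $\calO_s$.

We can now extract two limits. After rescaling the metric by $\eps^{-2}$, the fields $K$ converge to a Killing field of $g^J_1$, which is nonzero by our normalization. Hence it has the form $x\mapsto Sx$, with $S\neq0$ and $SJ=JS$. Without rescaling, they converge to a Killing field on the regular part of $\calO_s$. Its lift is a $\Gamma$-invariant Euclidean Killing field, so it has the form $x\mapsto S_0x$, with $S_0e_1=S_0e_2=0$.

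We claim that $S=S_0$. On $\{\eps\leq r\leq r_0\}$, the Christoffel symbols of $g_\eps$ in the coordinates $x$ are $O(\eps^4r^{-5}+\eps^4)$. Together with \eqref{eq:curv} and \eqref{eq:Kbound}, this shows that the Cartesian components of $\nabla K$ change by $O(R^{-4}+\eps^4)$ along a radial segment from $r=R\eps$ to $r=r_0$. Letting $\eps\to0$ and then $R\to\infty$ proves the claim.

Thus $S$ annihilates $e_1$ and $e_2$. Since it commutes with $J$, it also annihilates $Je_1=e_3$ and $Je_2=-e_4$. Hence $S=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The space $\calO_s$ deformation retracts onto $T^2/\{\pm1\}\cong S^2$. Replacing a cone over $\R P^3$ with a disc bundle over $S^2$ preserves simple connectivity and raises the Euler characteristic by one. Hence $X$ is simply connected and $\chi(X)=6$.

Let $g_\eps$ be the metric of Proposition \ref{prop:existence}. Since $\kappa=0$, the metric $g_A$ is a Kasner metric, by Lemma \ref{lem:soliton}. The decay of $H$ and the bound on $\|u\|_2$ give the asymptotics in (1). They imply $|\Rm|=O(t^{-2})$. Since $\sum p_j=1$, the volume of the cross-sections grows linearly in $t$, so the volume growth is quadratic.

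Einstein metrics are real-analytic \cite{DeTurckKazdan}. On a simply connected real-analytic Riemannian manifold, every Killing field defined on a connected open set extends globally, by a theorem of Nomizu \cite{Nomizu}. Proposition \ref{prop:killing} therefore excludes local Killing fields. The isometry group preserves the compact set on which $|\Rm|$ is maximal, so it is a compact Lie group with trivial Lie algebra. This proves (2).

Near the exceptional spheres, $\eps^{-2}g_\eps$ is $C^2$-close to Eguchi--Hanson metrics of both orientations, so neither $W^+$ nor $W^-$ vanishes identically. A Ricci-flat four-manifold which is locally reducible or locally symmetric is flat, and one which is K\"ahler has $W^+=0$ for the complex orientation. Berger's classification \cite{Besse} now gives (3).

Finally, $|\Rm|\leq C\ell^{-2}$ on $X$, while $\max|\Rm|\geq c\,\eps^{-2}$. The set on which $|\Rm|$ is maximal is therefore contained in $\{\ell\leq C\eps\}$. By symmetry it meets all four Eguchi--Hanson regions, so its diameter $d$ is bounded below. The scale-invariant quantity $d^2\max|\Rm|$ thus tends to infinity as $\eps\to0$, and there are infinitely many homothety classes.
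\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:typeIII}]
Fix either orientation. The discriminant of $W^+$ is real-analytic, so it is nonzero on a dense open set unless it vanishes identically. Suppose that it vanishes identically. Near a point where $W^+\neq0$, Derdzi\'nski's theorem (see \cite{Derdzinski} and \cite[Section 3.2]{LiSunSurvey}) shows that $|W^+|^{2/3}g_\eps$ is K\"ahler for some complex structure $\mathcal J$, and that $\mathcal J\nabla|W^+|^{-1/3}$ is a Killing field of $g_\eps$. This field vanishes by Theorem \ref{thm:main}. Then $|W^+|$ is locally constant and $g_\eps$ is itself locally K\"ahler, which forces $W^+=0$, a contradiction. Hence $g_\eps$ is of Type III.

For the last assertion we use \cite[Theorem 1.9]{CatinoDameno}. It states that a complete, noncompact Ricci-flat four-manifold with $W^+\not\equiv0$ and $\beta_+\leq c\,\alpha_+$ for some $c<1$ is conformally K\"ahler up to a double cover, provided that its volume growth is $O(R^\nu)$ and its curvature is $O(R^{-q})$ with $\nu<2+2q/3$. Here we may take $\nu=q=2$. For a conformally K\"ahler metric, $W^+$ has a repeated eigenvalue everywhere, so no such $c$ exists for $g_\eps$.
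\end{proof}

\begin{thebibliography}{99}

\bibitem{AADNS}
S. Aksteiner, L. Andersson, M. Dahl, G. Nilsson, W. Simon, \emph{Gravitational instantons with $S^1$ symmetry}, arXiv:2306.14567.

\bibitem{ADN1}
L. Andersson, M. Dahl, G. Nilsson, \emph{Toric gravitational instantons with four fixed points}, preprint, arXiv:2611.05333, 2026.

\bibitem{ADN2}
L. Andersson, M. Dahl, G. Nilsson, \emph{On the toric Bando--Kasue--Nakajima conjecture}, preprint, arXiv:2611.21430, 2026.

\bibitem{Besse}
A. L. Besse, \emph{Einstein manifolds}, Springer, Berlin, 1987.

\bibitem{Biquard}
O. Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein. I}, Invent. Math. \textbf{192} (2013), 197--252.

\bibitem{BiquardGauduchon}
O. Biquard, P. Gauduchon, \emph{On toric Hermitian ALF gravitational instantons}, Comm. Math. Phys. \textbf{399} (2023), 389--422.

\bibitem{BiquardMinerbe}
O. Biquard, V. Minerbe, \emph{A Kummer construction for gravitational instantons}, Comm. Math. Phys. \textbf{308} (2011), 773--794.

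\bibitem{BrendleKapouleas}
S. Brendle, N. Kapouleas, \emph{Gluing Eguchi--Hanson metrics and a question of Page}, Comm. Pure Appl. Math. \textbf{70} (2017), 1366--1401.

\bibitem{CatinoDameno}
G. Catino, D. Dameno, \emph{Conformal K\"ahler rigidity of Einstein four-manifolds}, preprint, arXiv:2607.21538, 2026.

\bibitem{ChenTeo}
Y. Chen, E. Teo, \emph{A new AF gravitational instanton}, Phys. Lett. B \textbf{703} (2011), 359--362.

\bibitem{Derdzinski}
A. Derdzi\'nski, \emph{Self-dual K\"ahler manifolds and Einstein manifolds of dimension four}, Compositio Math. \textbf{49} (1983), 405--433.

\bibitem{DeTurckKazdan}
D. DeTurck, J. Kazdan, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{14} (1981), 249--260.

\bibitem{EguchiHanson}
T. Eguchi, A. J. Hanson, \emph{Self-dual solutions to Euclidean gravity}, Ann. Physics \textbf{120} (1979), 82--106.

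\bibitem{FLW}
P. Figueras, J. Lucietti, T. Wiseman, \emph{Ricci solitons, Ricci flow, and strongly coupled CFT in the Schwarzschild Unruh or Boulware vacua}, Classical Quantum Gravity \textbf{28} (2011), 215018.

\bibitem{GibbonsPope}
G. W. Gibbons, C. N. Pope, \emph{The positive action conjecture and asymptotically Euclidean metrics in quantum gravity}, Comm. Math. Phys. \textbf{66} (1979), 267--290.

\bibitem{KorotkinNicolai}
D. Korotkin, H. Nicolai, \emph{A periodic analog of the Schwarzschild solution}, preprint, arXiv:gr-qc/9403029, 1994.

\bibitem{KunduriLucietti}
H. K. Kunduri, J. Lucietti, \emph{On the existence of toric ALE and ALF gravitational instantons}, preprint, arXiv:2604.15159, 2026.

\bibitem{Li}
M. Li, \emph{Classification results for conformally K\"ahler gravitational instantons}, preprint, arXiv:2310.13197, 2023.

\bibitem{LiSunHarmonic}
M. Li, S. Sun, \emph{Gravitational instantons and harmonic maps}, preprint, 2025.

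\bibitem{LiSunSurvey}
M. Li, S. Sun, \emph{Geometry of gravitational instantons}, arXiv:2606.10443, 2026.

\bibitem{Mueller}
M. Mueller, \emph{Rolling radii and a time-dependent dilaton}, Nuclear Phys. B \textbf{337} (1990), 37--48.

\bibitem{Myers}
R. C. Myers, \emph{Higher-dimensional black holes in compactified space-times}, Phys. Rev. D \textbf{35} (1987), 455--466.

\bibitem{Nomizu}
K. Nomizu, \emph{On local and global existence of Killing vector fields}, Ann. of Math. (2) \textbf{72} (1960), 105--120.

\bibitem{OzuchHigher}
T. Ozuch, \emph{Higher order obstructions to the desingularization of Einstein metrics}, Camb. J. Math. \textbf{9} (2021), 901--976.

\bibitem{OzuchStability}
T. Ozuch, \emph{Stability of gravitational instantons with a bounded Killing vector field}, preprint, arXiv:2608.31008, 2026.

\bibitem{Page78}
D. N. Page, \emph{A physical picture of the K3 gravitational instanton}, Phys. Lett. B \textbf{80} (1978), 55--57.

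\bibitem{Page81}
D. N. Page, \emph{A periodic but nonstationary gravitational instanton}, Phys. Lett. B \textbf{100} (1981), 313--315.

\bibitem{SunZhang}
S. Sun, R. Zhang, \emph{Collapsing geometry of hyperk\"ahler 4-manifolds and applications}, Acta Math. \textbf{232} (2024), 325--424.

\end{thebibliography}
\end{document}
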